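\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Sharp operator norm stability for lattices in $SL_n$, and dimension bounds for the approximate Atiyah-Segal homomorphism}
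\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in $SL_n(\R)$ or $SL_n(\C)$ with $n\geq 7$, for example $SL_n(\Z)$. We show that unitary $d\times d$ matrices satisfying the relations of $\Gamma$ up to $\epsilon$ in operator norm are within $C\epsilon(\log d)^2$ of a representation, and that the factor $(\log d)^2$ is optimal. Thus quasi-representations that are far from all representations first appear in dimension $\exp(\Theta(\epsilon^{-1/2}))$. For torsion-free cocompact $\Gamma$, this is also the dimension needed to realize any given non-flat $K$-theory class of $B\Gamma$. If $B\Gamma$ is even-dimensional, its $K$-area with respect to bundles of rank at most $d$ grows like $(\log d)^2$.

The main step is stability in the Schatten $p$-norm with constant $O(p^2)$. We correct a quasi-representation on a whole ball of radius about $p$ at once, using an ergodic theorem for quasi-representations and the Steinberg presentation of $SL_n$ over a valuation ring.
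\end{abstract}

\tableofcontents

\section{Introduction}

$K$-theory is the main source of approximate representations that are not close to any representation. Willett \cite{Wil} organizes this into an Atiyah-Segal type homomorphism $\alpha$ from a ring of quasi-representations of $\Gamma$ to the $K$-theory of $B\Gamma$, and proves that $\alpha$ is an isomorphism for many groups with the Haagerup property. For linear groups, Dadarlat \cite{Dad} showed that quasi-representations detect all even rational homology.

These are existence theorems, and they do not say how large the matrices have to be. In this paper we answer that question for a family of property (T) groups, to which the isomorphism theorem of \cite{Wil} does not apply. There is a threshold dimension: below it every quasi-representation is a small perturbation of a representation, and the topological examples appear at the threshold, up to a constant in the exponent.

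\subsection{Quasi-representations and their dimension}

Fix a finite presentation $\Gamma=\langle S\mid\mathcal R\rangle$ with $S\subseteq\Gamma\setminus\{1\}$. A \emph{quasi-representation} of dimension $d$ will mean a homomorphism $\phi$ from the free group $F_S$ to $U(d)$. Let $\|\cdot\|_p$ be the unnormalized Schatten norm, so that $\|\cdot\|_\infty$ is the operator norm, and put
$$
\df_p(\phi):=\max_{w\in\mathcal R}\|\phi(w)-1\|_p,\qquad \dist_p(\phi):=\inf_{\tau}\max_{s\in S}\|\phi(s)-\tau(s)\|_p,
$$
where $\tau$ ranges over homomorphisms $\Gamma\to U(d)$. Up to constants, a bound on $\df_\infty$ is the same as the approximate multiplicativity used in \cite{Wil}, taken on a large enough fixed finite set.

Throughout, $\KK$ is $\R$ or $\C$. Here is the main theorem.

\begin{theorem}\label{main}
Let $n\geq7$ and let $\Gamma$ be a lattice in $SL_n(\KK)$. There is $C>0$ such that the following hold for every quasi-representation $\phi$, of any dimension $d\geq2$.
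\begin{enumerate}[(i)]
\item $\dist_\infty(\phi)\leq C(\log d)^2\df_\infty(\phi)$.
\item If $2\leq p<\infty$ and $Cp^2\df_p(\phi)\leq1$, then $\dist_p(\phi)\leq Cp^2\df_p(\phi)$.
\end{enumerate}
\end{theorem}

No summand is added to $\phi$, and no invariant is assumed to vanish. For comparison, Voiculescu's almost commuting unitaries \cite{Voi} have defect $O(1/d)$ and are far from all representations of $\Z^2$.

\begin{theorem}\label{sharp}
Let $n\geq 3$ and let $\Gamma$ be a lattice in $SL_n(\KK)$. There are $c,C>0$ such that for all small $\epsilon>0$ there is a quasi-representation $\phi$ of dimension at most $e^{C/\sqrt\epsilon}$ with $\df_\infty(\phi)\leq\epsilon$ and $\dist_\infty(\phi)\geq c$.
\end{theorem}

So $(\log d)^2$ cannot be replaced by a function of smaller order in part (i). Taking $p$ comparable to $\epsilon^{-1/2}$ shows the same for $p^2$ in part (ii).

Now suppose that $\Gamma$ is torsion-free and cocompact, so that the locally symmetric space $M$ of $\Gamma$ is a closed manifold and a model for $B\Gamma$. A quasi-representation of small defect has a class $\alpha(\phi)\in K^0(M)$. This class is unchanged by small perturbations, and for a representation it is the class of the associated flat bundle \cite[Section 2]{Wil}. For $x\in K^0(M)$, let $d_x(\epsilon)$ be the least $d$ such that $x=\alpha(\phi)-\alpha(\phi')$ with $\phi,\phi'$ of dimension at most $d$ and operator norm defect at most $\epsilon$. If $x$ is a difference of flat unitary bundles then $d_x$ is bounded. All other classes, including torsion classes, behave in the same way.

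\begin{theorem}\label{as}
Let $n\geq7$ and let $\Gamma$ be a torsion-free cocompact lattice in $SL_n(\KK)$. If $x\in K^0(M)$ is not a difference of flat unitary bundles, then there are $c,C>0$ such that for all small $\epsilon$,
$$
e^{c/\sqrt\epsilon}\leq d_x(\epsilon)\leq e^{C/\sqrt\epsilon}.
$$
\end{theorem}

Gromov's $K$-area \cite{Gro} of an even-dimensional closed oriented Riemannian manifold is the supremum of $\|\text{curvature}\|^{-1}$ over unitary bundles with connection that have a non-zero Chern number. It is infinite for our manifolds $M$. Write $K\text{-area}_d$ for the supremum over bundles of rank at most $d$.

\begin{corollary}\label{karea}
If $M$ is as in Theorem \ref{as} and is even-dimensional, then $K\text{-area}_d(M)$ lies between two positive multiples of $(\log d)^2$ for all large $d$.
\end{corollary}

In particular, Gromov's construction of almost flat bundles from finite covers with large injectivity radius has the best possible order of curvature for its rank.

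\begin{remark}
The closest earlier results concern a fixed Schatten norm. De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT} deduced stability for $p=2$ from the vanishing of second cohomology. Lubotzky and Oppenheim \cite{LO} treated other finite $p>1$, for lattices over non-archimedean fields whose residue field is large in terms of $p$. Bader, Lubotzky, Sauer and Weinberger \cite{BLSW} proved stability for $p=2$ for most real lattices of rank at least three, including ours, using the vanishing theorem of Bader and Sauer \cite{BS}; see \cite{BBBS} for vanishing with $L^p$ coefficients. It is also shown in \cite{BLSW}, using \cite{Dad}, that most cocompact lattices are unstable in operator norm. As far as we know, none of this work controls the constants as $p\to\infty$, which is what Theorem \ref{main} requires. Other related results are Puschnigg's theorem on finitely summable Fredholm modules over higher rank lattices \cite{Pus}, and Zhang's bound on the size of the stabilizing summand for amenable groups \cite{Zha}.

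The restriction $n\geq7$ comes from the proof. We do not know the best range of $n$, we do not treat other simple groups, and the constant in Theorem \ref{main} is not effective.
\end{remark}

\subsection{Cohomological techniques}

On $d\times d$ matrices the operator norm is comparable to the Schatten norm with $p=\log d$, so part (i) of Theorem \ref{main} reduces to part (ii). As in \cite{DGLT}, we regard the defect as an approximate $2$-cocycle, and reduce it by finding a primitive. If one does this on a fixed generating set, each use of a spectral gap in the Schatten class costs a power of $p$. We instead take a ball of radius about $p$ as the generating set. Passing to that ball multiplies the defect by $p^2$, as the Dehn function is quadratic. We show that nothing further is lost.

This needs an ergodic theorem: a random walk on a copy of $SL_2$ averages out Schatten class valued functions in $O(p)$ steps. For representations this would follow by interpolation. For quasi-representations there is no space of invariant vectors to interpolate with, and we use the sharp uniform convexity inequality of Ball, Carlen and Lieb \cite{BCL}. The use of Mazur maps and commuting subgroups comes from \cite{BFGM}, and the use of filling inequalities to induce cocycles from non-uniform lattices comes from \cite{BS}.

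\subsection{Outline of paper}

Section \ref{ball sec} collects facts about lattices. Section \ref{ind sec} proves a Howe-Moore type lemma for quasi-representations, and Section \ref{erg sec} deduces the ergodic theorem. Section \ref{van sec} trivializes the induced cocycle, and Section \ref{back sec} proves Theorem \ref{main}. Section \ref{ex sec} builds the examples and proves the remaining results; its construction uses nothing from Sections \ref{ind sec} through \ref{back sec}.

\section{Lattices and large balls}\label{ball sec}

Let $\Gamma$ be a lattice in $G=SL_n(\KK)$, with $n\geq7$ until Section \ref{ex sec}. The letters $c,C$ denote positive constants that may change from line to line; they never depend on $p$ or $d$. We write $|\gamma|$ for word length and $B_r$ for the ball of radius $r$ in $\Gamma$. For $g\in G$ put $\ell(g):=\log\max\{\|g\|,\|g^{-1}\|\}$. By \cite{LMR} we have $|\gamma|\leq C(1+\ell(\gamma))$.

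Choose a shortest word for each $\gamma\in\Gamma$, with each $s\in S$ its own word, and let $\phi(\gamma)$ be the value of a quasi-representation on that word. The Dehn function of $\Gamma$ is quadratic: in the cocompact case this is by non-positive curvature, and otherwise it is a theorem of Leuzinger and Young \cite{LY}. So if a word $w$ of length $L$ represents $\gamma$, then
\begin{equation}\label{dehn}
\|\phi(w)-\phi(\gamma)\|_p\leq CL^2\df_p(\phi).
\end{equation}

Choose a Borel set $X\subseteq G$ with $G=\bigsqcup_\gamma\gamma X$ and $\ell(x)\leq\ell(\gamma x)$ for all $x\in X$ and $\gamma\in\Gamma$. Normalize Haar measure by $\vol(X)=1$. Write
$$
xg=\beta(x,g)(x\cdot g),\qquad \beta(x,g)\in\Gamma,\quad x\cdot g\in X.
$$
This defines a measure preserving right action of $G$ on $X$, and a cocycle $\beta$ with
\begin{equation}\label{beta}
|\beta(x,g)|\leq C(1+\ell(x)+\ell(g)+\ell(x\cdot g)).
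\end{equation}
We have $\vol\{x\in X\mid\ell(x)>t\}\leq Ce^{-ct}$ by \cite[Section 5]{KM}. Hence $\|\ell\|_{L^p(X)}\leq Cp$, and for each $N\geq1$,
\begin{equation}\label{mom}
\|(1+\ell/r)^N\|_{L^p(X)}\leq C_N\quad\text{whenever } r\geq p\geq1.
\end{equation}

\begin{definition}
For a map $\psi:B_r\to U(d)$ with $\psi(1)=1$, and with $p$ understood, put
$$
\delta(\psi):=\max\{\|\psi(\gamma)\psi(\gamma')-\psi(\gamma\gamma')\|_p\mid\gamma,\gamma',\gamma\gamma'\in B_r\}.
$$
We extend $\psi$ to $\Gamma$ by cutting the chosen word for $\gamma$ into $\lceil|\gamma|/r\rceil$ pieces of length at most $r$ and multiplying the values of $\psi$ on the pieces.
\end{definition}

\begin{lemma}\label{ext}
There are integers $r_0\geq2$ and $N$ such that for all integers $r\geq r_0$, all $\psi$ as above, and all $\gamma,\gamma'\in\Gamma$,
$$
\|\psi(\gamma)\psi(\gamma')-\psi(\gamma\gamma')\|_p\leq C\delta(\psi)\Big(1+\frac{|\gamma|+|\gamma'|}{r}\Big)^N.
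$$
\end{lemma}

\begin{proof}
Papasoglu \cite{Pap} shows that a quadratic Dehn function implies the loop division property: there are $r_0$ and $A$ such that each loop of length $L\geq r_0$ in the Cayley graph can be partitioned into at most $A$ loops of length at most $L/2$.

Take a closed geodesic polygon with $m$ sides, each of length at most $r$. After $\lceil\log_2m\rceil$ rounds of division it bounds a planar diagram with at most $Am^{\log_2A}$ faces, each of perimeter at most $r$. Keep as vertices only the corners of the polygon and the points of valence at least three. By Euler's formula there are $O(m^N)$ edges, where $N=\max\{1,\lceil\log_2A\rceil\}$, and each is labelled by an element of $B_r$. The vertices of a face are within distance $r$ of each other, so the product of the values of $\psi$ around a face with $j$ sides is within $j\delta(\psi)$ of $1$. Reversing an edge costs at most $\delta(\psi)$. By unitary invariance of the norm, the product around the polygon is within $Cm^N\delta(\psi)$ of $1$. Apply this to the polygon formed by the pieces of $\gamma$, $\gamma'$ and $\gamma\gamma'$.
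\end{proof}

\section{Induced quasi-representations}\label{ind sec}

Fix hyperbolic matrices $a,b\in SL_2(\R)$ that freely generate a Schottky group. No probability measure on the projective line over $\KK$ is invariant under both. A \emph{pair} will mean a two-element subset $I$ of $\{1,\dots,n\}$. Let $a_I,b_I\in G$ be the copies of $a,b$ in the coordinates $I$, and let $\mu_I$ be the uniform probability measure on $\{1,a_I^{\pm1},b_I^{\pm1}\}$.

A unitary representation of $G$ without invariant vectors is tempered on such a copy of $SL_2(\KK)$: by the Howe-Moore theorem its restriction to $SL_2(\KK)\ltimes\KK^2$ has no $\KK^2$-invariant vectors, so is induced from an amenable subgroup (see \cite[Chapter V]{HT}). As $\langle a,b\rangle$ is discrete and non-amenable, there is therefore $\lambda<1$ such that
\begin{equation}\label{gap}
\mu_I\text{ acts on }L^2(X)\ominus\C\text{ with norm at most }\lambda.
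\end{equation}

We need a substitute for this with coefficients in a quasi-representation. If $F_S$ acts isometrically on a Banach space via $\sigma$, and $\xi$ is a function from $X$ to that space, define
\begin{equation}\label{ind}
(\hat\sigma(g)\xi)(x):=\sigma(\beta(x,g))\xi(x\cdot g).
\end{equation}
Call $\xi$ \emph{contractive} if $\|\xi(x)\|\leq1$ for all $x$. The proof of the next lemma adapts the usual argument for relative property (T) of $SL_2(\KK)\ltimes\KK^2$.

\begin{lemma}\label{hm}
For each $\eta>0$ there is $\kappa>0$ with the following property. Let $\sigma$ be a unitary representation of $F_S$ with $\|\sigma(w)-1\|\leq\kappa$ for $w\in\mathcal R$. Let $I$ be a pair, and let $\xi$ be contractive with $\|\hat\sigma(l)\xi-\xi\|_{L^2}\leq\kappa$ for $l\in\{a_I,b_I\}$. Then $v:=\int_X\xi$ satisfies $\|\xi-v\|_{L^2}\leq\eta$ and $\|\sigma(s)v-v\|\leq\eta$ for $s\in S$.
\end{lemma}

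\begin{proof}
Fix $I$, and take $\sigma_k,\xi_k$ satisfying the hypotheses with $\kappa\to0$. Put
$$
\Theta(g):=\limsup_k\|\hat\sigma_k(g)\xi_k-\xi_k\|_{L^2}.
$$
By dominated convergence, $\Theta(gh)\leq\Theta(g)+\Theta(h)$ and $\Theta(g^{-1})=\Theta(g)$. We first show that $\Theta=0$.

Fix $j\notin I$. Let $V\cong\KK^2$ be the group of matrices $1+\sum_{i\in I}t_ie_{ij}$, or its transpose. It is normalized by $a_I$ and $b_I$. Extend $\xi_k$ by zero to $G$, and let $\rho$ denote right translation on vector valued $L^2$ functions on $G$. A bounded Borel function $f$ on $\widehat V$ gives an operator $\rho(f)$. Let $\nu_k$ be the spectral measure $\nu_k(f)=\langle\rho(f)\xi_k,\xi_k\rangle$. We claim that $(\nu_k)$ is tight.

Let $l\in\{a_I,b_I\}$, and write $\rho(l)^{-1}\rho(f)\rho(l)=\rho(f^l)$. Given $\zeta>0$, choose disjoint compact sets $Q_1,\dots,Q_s\subseteq X$, of total measure at least $1-\zeta^2$, on which $\beta(\cdot,l)$ takes constant values $\gamma_i$. The sets $Q_i':=\gamma_i^{-1}Q_il\subseteq X$ are also compact and disjoint. The function $1_{Q_i}\hat\sigma_k(l)\xi_k$ is obtained from $\rho(l)(1_{Q_i'}\xi_k)$ by a left translation and a constant unitary, both of which commute with $\rho$. Hence
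$$
\langle\rho(f)1_{Q_i}\xi_k,1_{Q_i}\xi_k\rangle-\langle\rho(f^l)1_{Q_i'}\xi_k,1_{Q_i'}\xi_k\rangle\to0.
$$
If the Fourier transform of $f$ is supported close enough to the identity of $V$, then $\rho(f)$ has no cross terms between different $Q_i$, and $\rho(f^l)$ has none between different $Q_i'$. By convolution, any bounded Lipschitz $f$ is uniformly within $C_\zeta\operatorname{Lip}(f)$ of such a function with no larger supremum norm. So for bounded Lipschitz $f$,
$$
\limsup_k|\nu_k(f)-\nu_k(f^l)|\leq4\zeta\|f\|_\infty+2C_\zeta\operatorname{Lip}(f).
$$
Let $\nu$ be a subsequential limit of $(\nu_k)$ on the radial compactification of $\widehat V$. Apply the inequality to $f(\theta)=\min\{1,t|\theta|\}f_0(\theta/|\theta|)$ with $f_0$ Lipschitz on the sphere. Let $t\to0$ and then $\zeta\to0$. We find that the restriction of $\nu$ to the sphere at infinity is invariant under $a_I$ and $b_I$. Its image on the projective line must vanish, which proves the claim.

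Tightness gives $\limsup_k\|\rho(u)\xi_k-\xi_k\|\to0$ as $u\to1$ in $V$. The functions $\hat\sigma_k(u)\xi_k$ and $\rho(u)\xi_k$ agree on $X\cap Xu^{-1}$, whose measure tends to one. So $\Theta(u)\to0$ as $u\to1$. Now $\Theta$ is invariant under conjugation by $a_I$, and each eigenline of $a_I$ in $V$ is contracted by $a_I$ or by its inverse. Hence $\Theta$ vanishes on $V$. The various groups $V$ generate $G$, so $\Theta=0$.

Finally, fix $\gamma\in\Gamma$. Substituting $g=x^{-1}\gamma y$ gives
$$
\int_X\int_X\|\sigma_k(\gamma)\xi_k(y)-\xi_k(x)\|^2\,dy\,dx=\int_G\int_{\{x\mid\beta(x,g)=\gamma\}}\|(\hat\sigma_k(g)\xi_k-\xi_k)(x)\|^2\,dx\,dg.
$$
The inner integral on the right tends to zero. It is bounded by $4\vol\{x\mid\beta(x,g)=\gamma\}$, which is integrable in $g$. So the left side tends to zero, and the cases $\gamma=1$ and $\gamma\in S$ give the lemma.
\end{proof}

\section{An ergodic theorem}\label{erg sec}

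In this section and the next we fix sequences of exponents $p_k\in[2,\infty)$, quasi-representations $\phi_k$, and maps $\psi_k:B_{r_k}\to U(d_k)$ with $\psi_k(1)=1$. Here $r_k:=\lfloor r_0p_k\rfloor$ and $d_k=\dim\phi_k$. We usually omit the index $k$, and we write $\epsilon:=\df_p(\phi)$ and $\delta:=\delta(\psi)$. We assume that
\begin{equation}\label{standing}
r^2\epsilon\to0,\qquad\max_{\gamma\in B_r}\|\psi(\gamma)-\phi(\gamma)\|_p\to0,\qquad\delta>0.
\end{equation}
By line \eqref{dehn}, $\delta\to0$, and $\psi-\phi\to0$ uniformly on $B_{mr}$ for each fixed $m$.

Let $S_p$ be $M_d(\C)$ with the Schatten norm, and let $L_p:=L^p(X;S_p)$. Its dual is $L_q$, where $1/p+1/q=1$. Let $\pi(g)$ and $\sigma(g)$ be the isometries of these spaces obtained from line \eqref{ind} using $\Ad\psi$ and $\Ad\phi$ respectively. Call a sequence $g=(g_k)$ in $G$ \emph{moderate} if $\ell(g_k)=O(r_k)$. For a positive integer $m$, put
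$$
P_{I,m}:=\sum_l\mu_I^{*mr}(l)\pi(l).
$$

\begin{proposition}\label{erg}
For each $\eta>0$ there is $m$ such that for all pairs $I$ and all moderate $g$,
$$
\limsup_k\|P_{I,m}^2(\pi(g)-1)\|_{L_p\to L_p}\leq\eta.
$$
\end{proposition}

We will use three known inequalities. The first is from \cite{BCL}: if $1<q\leq2$ and $\|z\|_q=\|z'\|_q$, then
\begin{equation}\label{bcl}
\Big\|\frac{z+z'}2\Big\|_q^2+(q-1)\Big\|\frac{z-z'}2\Big\|_q^2\leq\|z\|_q^2.
\end{equation}
It passes from $S_q$ to $L_q$ by viewing simple functions as block diagonal matrices.

The second is $\|A^\theta-B^\theta\|_s\leq\||A-B|^\theta\|_s$ for positive matrices, $0<\theta\leq1$ and $s\geq1$ \cite{And}. Together with H\"older's inequality, it shows that for positive $A,B$ in the unit ball of $S_q$,
\begin{equation}\label{mazur}
\begin{aligned}
\|A^{q/2}-B^{q/2}\|_2&\leq\|A-B\|_q^{q/2},\\
\|A-B\|_q&\leq2\|A^{1/2}-B^{1/2}\|_{2q}\leq2\|A^{q/2}-B^{q/2}\|_2^{1/q}.
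\end{aligned}
\end{equation}

The third is Ozawa's form of property (T) \cite{Oza}: if $\Delta=\sum_{s\in S}(1-s)^*(1-s)$, then $\Delta^2-c\Delta$ is a finite sum of hermitian squares in $\R[\Gamma]$ for some $c>0$. Lifting this identity to $F_S$ shows that $\Ad\phi(\Delta^2-c\Delta)\geq-C\epsilon$ on $S_2$. So, with new constants,
\begin{equation}\label{oz}
\operatorname{spec}(\Ad\phi(\Delta))\subseteq[0,C\epsilon]\cup[c,\infty).
\end{equation}

\begin{proof}[Proof of Proposition \ref{erg}]
Write $P=P_{I,m}$ and $\mu=\mu_I$. We must bound $(\pi(g)^*-1)(P^*)^2y$ for unit vectors $y\in L_q$. It is enough to obtain the bound $C\sqrt\eta+o(1)$ for $\eta<1$ and large $m$.

\emph{Step 1: reduction to contractive functions.} Let $f(x)=\|y(x)\|_q$. Then $\|(P^*y)(x)\|_q\leq(\mu^{*mr}f)(x)$. Interpolating line \eqref{gap} with the trivial bound on $L^1(X)$ gives
$$
\Big\|\mu^{*mr}f-\int_Xf\Big\|_{L^q}\leq2\lambda^{2mr/p}\leq2\lambda^{2m}.
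$$
As $\int f\leq1$, the function $P^*y$ is within $2\lambda^{2m}$ of a contractive function. Splitting that function into four positive parts, it suffices to bound $(\pi(g)^*-1)P^*z$ for $z$ positive and contractive.

\emph{Step 2: comparison with powers of one operator.} Let $T:=\sum_l\mu(l)\sigma(l)$, acting on $L_q$. We claim that for contractive $z$, moderate $g$, and $t\leq mr$,
\begin{equation}\label{comp}
T^tz-\sum_l\mu^{*t}(l)\sigma(l)z\to0,\qquad\pi(g)^*z-\sigma(g^{-1})z\to0
\end{equation}
in $L_q$. Indeed, $(T^tz)(x)$ is an average over paths $(l_1,\dots,l_t)$ of terms $\Ad\phi(w)z(x\cdot l_1\cdots l_t)$, where $w$ is a word representing $\beta(x,l_1\cdots l_t)$. By line \eqref{beta}, the mean length of $w$ over $x$ and paths is at most $Ct$. So $w$ has length at most $Ar$ outside a set of probability $Cm/A$. For such $w$, line \eqref{dehn} lets us replace $w$ by the chosen word, with error $CA^2r^2\epsilon\to0$. Letting $A\to\infty$ gives the first limit. The second is proved in the same way, as $\pi(g)^*$ is the inverse of $\pi(g)$ and $\psi-\phi\to0$ on $B_{Ar}$.

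These limits hold for every choice of sequences. They are therefore uniform over $\ell(g)\leq Ar$ for each fixed $A$, and can be averaged. As $\mu$ is symmetric, $P^*z-T^{mr}z\to0$.

\emph{Step 3: uniform convexity.} Put $z_t:=T^tz$, which is positive and contractive. For $l\in\{a_I,b_I\}$, the vector $z_{t+1}$ is a convex combination of $\frac12(z_t+\sigma(l)z_t)$, with weight $2/5$, and vectors of norm $\|z_t\|$. By line \eqref{bcl},
$$
\|z_{t+1}\|^2\leq\|z_t\|^2-\frac{q-1}{10}\|\sigma(l)z_t-z_t\|^2.
$$
Since $q-1\geq1/r$, there is $t<mr$ with $\|\sigma(l)z_t-z_t\|^2\leq10/m$ for both values of $l$.

\emph{Step 4: property (T).} The function $\xi:=z_t^{q/2}$ is contractive with values in $S_2$. By line \eqref{mazur}, $\|\sigma(l)\xi-\xi\|_{L_2}\leq(10/m)^{1/4}$ for $m\geq10$. So Lemma \ref{hm} applies for $m$ and $k$ large, and the positive matrix $v=\int\xi$ satisfies its conclusion. By line \eqref{oz}, $v$ is within $C\eta$ of a vector that each generator moves by at most $C\sqrt\epsilon$. Hence
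$$
\|\Ad\phi(\gamma)v-v\|_2\leq C\eta+C|\gamma|\sqrt\epsilon.
$$
Let $\bar z$ be the constant function $v^{2/q}$. For moderate $h$ we have $\int_X|\beta(x,h)|\,dx=O(r)$, and $r\sqrt\epsilon\to0$. So line \eqref{mazur} gives
$$
\|z_t-\bar z\|_{L_q}\leq2\sqrt\eta,\qquad\|\sigma(h)\bar z-\bar z\|_{L_q}\leq C\sqrt\eta+o(1),
$$
with $C$ independent of $h$ and $m$. By line \eqref{comp}, both $T^{mr-t}\bar z$ and $\pi(g)^*\bar z$ are within $C\sqrt\eta+o(1)$ of $\bar z$. Since $P^*z=T^{mr-t}z_t+o(1)$, we get $\|(\pi(g)^*-1)P^*z\|\leq C\sqrt\eta+o(1)$.
\end{proof}

\section{Trivializing the defect cocycle}\label{van sec}

Fix a non-principal ultrafilter $\omega$. Let $\OO$ be the ring of sequences $(t_k)$ in $\KK$ with $\log(1+|t_k|)=O(r_k)$, modulo equality $\omega$-almost everywhere. It is a valuation ring of the ultrapower of $\KK$, so is local. The group $H:=SL_n(\OO)$ consists of the classes of moderate sequences. A subset of $H$ is \emph{bounded} if $\lim_\omega\ell(g_k)/r_k$ is bounded on it. For a pair $I$, let $H_I$ be the copy of $SL_{n-2}(\OO)$ in the coordinates outside $I$. These subgroups generate $H$.

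In the Banach space ultraproduct of the spaces $L_{p_k}$, let $\E$ be the closure of the sequences $(F_k)$ with $\sup_{k,x}\|F_k(x)\|_{p_k}<\infty$. Lemma \ref{ext} and lines \eqref{beta} and \eqref{mom} show that $\pi(g)\pi(h)F-\pi(gh)F=O(\delta)$ for such a sequence and moderate $g,h$. Thus $\pi$ defines an isometric representation of $H$ on $\E$, which we write as $F\mapsto gF$.

Define
$$
\mathsf c(\gamma,\gamma'):=\delta^{-1}\big(\psi(\gamma)\psi(\gamma')\psi(\gamma\gamma')^{-1}-1\big),\qquad\hat{\mathsf c}(g,h)(x):=\mathsf c(\beta(x,g),\beta(x\cdot g,h)).
$$
For $g,h$ in a bounded set, Lemma \ref{ext} bounds $\|\hat{\mathsf c}(g,h)(x)\|_p$ by a constant times $W(x)^N$, where $W(x)=1+(\ell(x)+\ell(x\cdot g)+\ell(x\cdot gh))/r$. By line \eqref{mom}, $\|W^N1_{W>A}\|_{L^p}\leq C/A$. So $\hat{\mathsf c}(g,h)$ lies in $\E$, as does any sequence of averages of such functions with arguments in a bounded set. Expanding a product $\psi(\gamma)\psi(\gamma')\psi(\gamma'')$ in two ways gives the cocycle identity for $\mathsf c$, up to $\delta$ times products of two values of $\mathsf c$. The Schatten norm is submultiplicative, so line \eqref{mom} with exponent $2N$ shows that $\hat{\mathsf c}$ is a normalized cocycle on $H$:
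$$
g\hat{\mathsf c}(h,l)-\hat{\mathsf c}(gh,l)+\hat{\mathsf c}(g,hl)-\hat{\mathsf c}(g,h)=0.
$$

\begin{definition}
A function $H\to\E$ is \emph{internal} if it has the form $(g_k)\mapsto(Z_k(g_k,\cdot))$ for Borel functions $Z_k:G\times X\to M_{d_k}(\C)$. It is \emph{approximable} if on each bounded set it is a uniform limit of internal functions. We use the same terms for functions on the subgroups $H_I$ and on root subgroups.
\end{definition}

A norm bound on an internal expression that holds for all arguments in a bounded set also holds, up to any positive error, uniformly in the arguments for $\omega$-almost all $k$. To see this, choose nearly the worst arguments for each $k$. In particular, identities between internal expressions can be averaged over the measures $\mu_I^{*r}$.

\begin{proposition}\label{van}
There is an approximable function $\hat{\mathsf b}:H\to\E$ such that
$$
\hat{\mathsf c}(g,h)=\hat{\mathsf b}(g)+g\hat{\mathsf b}(h)-\hat{\mathsf b}(gh)\quad\text{for all }g,h\in H.
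$$
\end{proposition}

We first need a lemma. Let $P_I$ be the operator on $\E$ induced by $P_{I,1}$, so that $P_I^m$ is induced by $P_{I,m}$. It commutes with $H_I$, and with $P_J$ when $J$ is disjoint from $I$. The graph whose vertices are the pairs in a set with at least five elements, and whose edges join disjoint pairs, is connected.

\begin{lemma}\label{proj}
As $m\to\infty$, the operators $P_I^m$ converge in norm to an $H$-equivariant projection $E$ of $\E$ onto its invariant vectors, which does not depend on $I$.
\end{lemma}

\begin{proof}
The numbers $\eta_m:=\max_I\sup_{g\in H}\|P_I^m(g-1)\|$ decrease to zero by Proposition \ref{erg}. Averaging gives $\|P_I^mP_J^{m'}-P_I^m\|\leq\eta_m$. For disjoint $I,J$ the two operators commute, so $\|P_I^m-P_J^{m'}\|\leq\eta_m+\eta_{m'}$. By connectedness all the sequences have a common limit $E$. It is idempotent, fixes invariant vectors, and satisfies $Eg=E$. It commutes with every $H_I$, so also $gE=E$.
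\end{proof}

\begin{proof}[Proof of Proposition \ref{van}]
A cocycle $\mathsf z$ with values in an $H$-module defines an extension of $H$, with product $(v,g)(v',h)=(v+gv'+\mathsf z(g,h),gh)$. The map $g\mapsto(-\mathsf b(g),g)$ is a homomorphism exactly when $\mathsf b$ is a primitive of $\mathsf z$. We split the extensions for $(1-E)\hat{\mathsf c}$ and $E\hat{\mathsf c}$ separately.

We use the following facts on the Steinberg group $St_n(\OO)$, with generators $x_{ij}(t)$. Each defining relation involves at most four indices. As $\OO$ is local, $St_n(\OO)\to H$ is onto, and its kernel is generated by the symbols $\{s,t\}$ with $s,t\in\OO^\times$ \cite{Ste}. A symbol is a word of fixed length in $x_{12}$ and $x_{21}$, with arguments among $\pm1,\pm s^{\pm1},\pm t^{\pm1},\pm(st)^{\pm1}$. Symbols are bimultiplicative and skew-symmetric \cite[Section 9]{Mil}.

\emph{The cocycle $(1-E)\hat{\mathsf c}$.} For commuting $g,h$, put $\Lambda(g,h):=\hat{\mathsf c}(g,h)-\hat{\mathsf c}(h,g)$. Suppose $l$ commutes with $g$ and $h$. The alternating sum of the cocycle identities for $(l,g,h)$, $(g,l,h)$ and $(g,h,l)$ gives
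\begin{equation}\label{id1}
(1-l)\hat{\mathsf c}(g,h)=\Lambda(g,l)+g\Lambda(h,l)-\Lambda(gh,l).
\end{equation}
If $g$ and $h$ also commute, then antisymmetrizing in them gives
\begin{equation}\label{id2}
(1-l)\Lambda(g,h)+(1-g)\Lambda(h,l)+(1-h)\Lambda(l,g)=0.
\end{equation}
We write $I$ in place of an argument of $\Lambda$ to denote its average over $\mu_I^{*r}$.

By Lemma \ref{proj}, the series $R_I:=\sum_{j\geq0}P_I^j(1-E)$ converges in norm. The operator $R_I$ is a norm limit of polynomials in $P_I$, and $R_I(1-P_I)=1-E$. By line \eqref{id1},
$$
\mathsf b_I(g):=R_I\Lambda(g,I)
$$
is an approximable primitive of $(1-E)\hat{\mathsf c}$ on $H_I$. For disjoint pairs put $u_{IJ}:=R_IR_J\Lambda(I,J)=-u_{JI}$. Averaging line \eqref{id2} over two of its arguments, and over all three, gives
$$
\mathsf b_I(g)-\mathsf b_J(g)=(g-1)u_{IJ}\quad(g\in H_I\cap H_J),\qquad u_{IJ}+u_{JL}+u_{LI}=0
$$
for mutually disjoint pairs.

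So $u$ is a $1$-cocycle on the matching complex, whose simplices are the sets of mutually disjoint pairs. This complex is simply connected for $n\geq8$ \cite{BLVZ}, and has first homology $\Z/3$ for $n=7$ \cite{Bou}. Hence $u_{IJ}=v_I-v_J$ for some $v_I\in\ker E$. Replace $\mathsf b_I(g)$ by $\mathsf b_I(g)-(g-1)v_I$. The primitives now agree on $H_I\cap H_J$ whenever $I$ and $J$ are disjoint.

By connectedness, the lift of an elementary matrix $x_{ij}(t)$ determined by $\mathsf b_I$ is the same for all $I$ avoiding $i$ and $j$. Each Steinberg relation and each symbol lies in a single $H_I$, where the lift is a homomorphism. So these lifts define a splitting over $H$.

\emph{The cocycle $E\hat{\mathsf c}$.} Its extension is central. By \cite[Theorem 5.10]{Mil} and its proof, $St_n(\OO)$ maps to this extension, with $x_{ij}(t)$ sent to the commutator of $(0,x_{ih}(t))$ and $(0,x_{hj}(1))$ for any third index $h$. The symbols give a skew-symmetric bimultiplicative map $\OO^\times\times\OO^\times\to E\E$. Put $\nu(t):=\lim_\omega r_k^{-1}\log|t_k|$, a homomorphism from $\OO^\times$ onto $\R$. Our map is bounded on sets where $\nu(s)$ and $\nu(t)$ are bounded, as $\hat{\mathsf c}$ is bounded on bounded sets. Taking powers of $s$ shows that it vanishes when $\nu(s)=0$. So it comes from a locally bounded biadditive map on $\R\times\R$. Such a map is bilinear, and being skew-symmetric it is zero. This extension therefore splits as well.

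In both cases the primitive is approximable on each root subgroup. Gaussian elimination with largest pivots writes any $g\in G$ as a product of a fixed number of elementary matrices, with entries that are Borel in $g$ and bounded by $Ce^{C\ell(g)}$. Allowing zero entries, the order of the root subgroups can be fixed. The formula for the product in the extension then shows that both primitives are approximable on $H$. Let $\hat{\mathsf b}$ be their sum.
\end{proof}

\section{Back to quasi-representations of the lattice}\label{back sec}

We now bring the primitive back to $\Gamma$. The point is that a ball of radius $O(p)$ in $G$ has volume $e^{O(p)}$, which costs only a constant in an $L^p$ norm.

\begin{proposition}\label{improve}
There is $\eta_0>0$ with the following property. Let $2\leq p<\infty$ and $r=\lfloor r_0p\rfloor$. Suppose that $r^2\df_p(\phi)\leq\eta_0$, and that $\psi:B_r\to U(d)$ is unital and uniformly within $\eta_0$ of $\phi$ in $\|\cdot\|_p$. Then there is a unital $\psi':B_r\to U(d)$, uniformly within $\delta(\psi)/\eta_0$ of $\psi$, with $\delta(\psi')\leq\delta(\psi)/2$.
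\end{proposition}

\begin{proof}
Otherwise, counterexamples for $\eta_0=1/k$ give sequences as in line \eqref{standing}. Choose a relatively compact Borel set $\Omega\subseteq X$ of measure at least $1/2$. Choose $m_0$ with $\ell(x^{-1}\gamma y)\leq m_0r$ for all $x,y\in\Omega$ and $\gamma\in B_r$.

Let $\eta>0$. Proposition \ref{van} gives Borel functions $Z=Z_k$ and a constant $A$ such that for $\omega$-almost all $k$,
$$
\|Z(g)\|_{L_p}\leq A,\qquad\|\hat{\mathsf c}(g,h)-Z(g)-\pi(g)Z(h)+Z(gh)\|_{L_p}\leq\eta
$$
whenever $\ell(g),\ell(h),\ell(gh)\leq m_0r$. Let $x_0,x_1,x_2$ be independent and uniformly distributed in $\Omega$, and define
$$
\mathsf b(\gamma):=\mathbb E\,Z(x_0^{-1}\gamma x_1)(x_0)\qquad(\gamma\in B_r).
$$
Let $\gamma,\gamma',\gamma\gamma'\in B_r$, and put $g=x_0^{-1}\gamma x_1$ and $h=x_1^{-1}\gamma'x_2$. Then $\beta(x_0,g)=\gamma$, $x_0\cdot g=x_1$ and $\beta(x_1,h)=\gamma'$. Therefore
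\begin{multline}\label{transfer}
\mathsf c(\gamma,\gamma')-\mathsf b(\gamma)-\Ad\psi(\gamma)\mathsf b(\gamma')+\mathsf b(\gamma\gamma')\\
=\mathbb E\,\big(\hat{\mathsf c}(g,h)-Z(g)-\pi(g)Z(h)+Z(gh)\big)(x_0).
\end{multline}
The map $(x_0,x_1,x_2)\mapsto(x_0,g,h)$ preserves Haar measure. By Jensen's inequality, the $p$-norm of the matrix in line \eqref{transfer} is at most
$$
\big(8\vol\{\ell\leq m_0r\}^2\big)^{1/p}\eta\leq C\eta,
$$
as $r\leq r_0p$. In the same way $\|\mathsf b(\gamma)\|_p\leq CA$. Fix $\eta$ with $C\eta\leq1/20$.

On $B_r$ we have $\mathsf c+\mathsf c^*=-\delta\mathsf c\mathsf c^*=O(\delta)$, so we may replace $\mathsf b$ by its skew-adjoint part. The case $\gamma=\gamma'=1$ gives $\|\mathsf b(1)\|_p\leq1/20$, and we reset $\mathsf b(1)=0$. The left side of line \eqref{transfer} now has norm at most $1/5+O(\delta)$. Put $\psi'(\gamma):=e^{-\delta\mathsf b(\gamma)}\psi(\gamma)$. Then $\psi'(\gamma)\psi'(\gamma')\psi'(\gamma\gamma')^{-1}-1$ equals $\delta$ times that left side, up to $O(\delta^2)$. So for $\omega$-almost all $k$ we have $\delta(\psi')\leq\delta/2$ and $\|\psi'(\gamma)-\psi(\gamma)\|_p\leq CA\delta\leq k\delta$. This is a contradiction.
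\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For part (ii), let $\psi_0=\phi|_{B_r}$. By line \eqref{dehn}, $\delta(\psi_0)\leq Cr^2\df_p(\phi)$. If $p^2\df_p(\phi)$ is small enough, then $r^2\df_p(\phi)\leq\eta_0$ and $2\delta(\psi_0)/\eta_0\leq\eta_0$. We can then apply Proposition \ref{improve} repeatedly, always with the same $\phi$, as the total displacement is at most $2\delta(\psi_0)/\eta_0$. The maps converge to some $\tau$ with $\delta(\tau)=0$. This extends to a representation of $\Gamma$ by Lemma \ref{ext}, and is within $Cp^2\df_p(\phi)$ of $\phi$ on $S$.

For part (i), take $p=\max\{2,\log d\}$, so that $\|\cdot\|_\infty\leq\|\cdot\|_p\leq e\|\cdot\|_\infty$. If the hypothesis of part (ii) holds, we are done. If it fails, the claim follows after increasing $C$, because $\dist_\infty(\phi)\leq2$.
\end{proof}

\section{Examples from the dual Dirac construction}\label{ex sec}

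The examples are finite-dimensional truncations of Kasparov's $\gamma$-element \cite{Kas}. The idea of truncating it is used in \cite{Dad}; our task is to keep track of the dimension. The obstruction in the proof of Theorem \ref{sharp}, a dimension that is wrong by one, is modelled on an argument of Becker and Lubotzky \cite{BL}. In this section $n\geq3$ unless stated otherwise.

Let $Y$ be the symmetric space of $G$, with base point $o$. Let $\mathcal V$ be the trivial line bundle on $Y$ or, if $\Gamma$ is torsion-free and cocompact, the pullback of any Hermitian bundle with connection on $M$. Constants may now depend on $\mathcal V$. Let $\HH$ be the space of $L^2$ forms on $Y$ with values in $\mathcal V$, with parity grading $\varepsilon$ and with the natural representation $\pi$ of $\Gamma$. For $y\in Y$ put $\varrho_y:=d(\cdot,y)$ and
$$
D_y:=d_\nabla+d_\nabla^*+\operatorname{ext}(\varrho_y\,d\varrho_y)+\operatorname{int}(\varrho_y\,d\varrho_y).
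$$
Write $D=D_o$ and $\varrho=\varrho_o$. We use the following standard properties of these odd self-adjoint operators.
\begin{enumerate}[(a)]
\item $D^2\geq\nabla^*\nabla+\varrho^2/2-C$. This follows from the Weitzenb\"ock formula, as the curvatures are bounded and the Hessian of $\varrho^2$ is $O(1+\varrho)$.
\item $\|D_y-D_{y'}\|\leq d(y,y')$, as inverse exponential maps are $1$-Lipschitz in non-positive curvature. Also $\pi(\gamma)D_y\pi(\gamma)^{-1}=D_{\gamma y}$.
\item The index of $D$ is $\rank\mathcal V$. In the torsion-free cocompact case, the index in $K^0(M)$ of the equivariant family $(D_y)_{y\in Y}$ is $[\mathcal V]$. These are forms of Kasparov's theorem that the product of the dual Dirac and Dirac elements is one \cite[Sections 4 and 5]{Kas}: on scaling up the potential, the low spectral subspace of $D_y$ concentrates at $y$ and is identified with $\mathcal V_y$.
\end{enumerate}

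\begin{lemma}\label{weyl}
For $R\geq1$, let $W$ be the spectral subspace of $D$ for $[-R,R]$. Then $\dim W\leq e^{CR}$, and $\|1_{\{\varrho>CR\}}w\|\leq e^{-R}\|w\|$ for $w\in W$.
\end{lemma}

\begin{proof}
Use (a), the min-max principle, the Golden-Thompson inequality, and the bound $O(t^{-\dim Y/2})$ for the heat kernel of $\nabla^*\nabla$ at times $t\leq1$. They give
$$
\dim W\leq Ce^R\Tr e^{-(\nabla^*\nabla+\varrho^2/2)/R}\leq Ce^RR^{\dim Y/2}\int_Ye^{-\varrho^2/2R}\leq e^{CR},
$$
as volumes of balls grow at most exponentially. For a unit eigenvector $w\in W$ and a bounded $1$-Lipschitz function $f$, property (a) and integration by parts give the Agmon estimate
$$
\int_Y(\varrho^2/2-C-R^2)e^{2f}|w|^2\leq0.
$$
Letting $f$ increase to $\varrho$ gives $\|e^\varrho w\|\leq e^{CR}$. The second claim follows on summing over an orthonormal basis of eigenvectors and increasing $C$.
\end{proof}

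We now build the quasi-representation. Choose a smooth odd real function $\theta$ that is constant on $[1,\infty)$ with $e^{i\theta(1)}=-1$. Put $U:=e^{i\theta(D/R)}$, so that $\varepsilon U\varepsilon=U^*$. Then
$$
P:=\tfrac12(1+\varepsilon U)\quad\text{and}\quad P_-:=\tfrac12(1-\varepsilon)
$$
are projections. Their difference $T=\frac12\varepsilon(1+U)$ is supported on $W$, and $\Tr T$ is the index of $D$. The function $1+e^{i\theta}$ is smooth and compactly supported, so (b) gives $\|[P,\pi(s)]\|\leq C/R$ for $s\in S$.

Pull forms back to $G$ and cut along the translates of $X$. This embeds $\HH$ equivariantly in $\ell^2(\Gamma)\otimes\K$ for a graded Hilbert space $\K$. We extend $T$ by zero, let $P_-$ be the projection onto the odd part of the larger space, and again put $P=P_-+T$. By Lemma \ref{weyl}, the choice of $X$, and \cite{LMR}, vectors in $W$ are supported over a ball $B=B_{CR}$ up to relative error $e^{-R}$. Their coordinates over $B$ lie in a graded subspace $\K_0\subseteq\K$ of dimension at most $e^{CR}$.

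Let $Q$ be the projection onto $\ell^2(B)\otimes\K_0$, and let $\chi$ be the characteristic function of $(1/2,\infty)$. For large $R$, the projection $\chi(P_-+QTQ)$ is within $Ce^{-R}$ of $P$. It has the form $P_-+T'$ with $T'=QT'Q$. The relative index of two projections is stable under such a perturbation, so $\Tr T'=\rank\mathcal V$. Also $\|[T',\pi(s)]\|\leq C/R$.

By Margulis' arithmeticity theorem, $\Gamma$ embeds in some $GL_m(\Z)$. Reducing modulo an integer of size $e^{CR}$ gives a finite quotient $\overline\Gamma$ of order $e^{O(R)}$ into which any prescribed ball of radius $O(R)$ injects. Choose that ball to have at least twice the radius of $B$, and at least $100|B|$ elements. Let $\bar\pi$ be the representation on $\ell^2(\overline\Gamma)\otimes\K_0$, let $\bar\pi_-$ be its odd part, and let $\bar P_-$ be the corresponding projection. We can regard $Q$ and $T'$ as operators on this space. Then
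$$
\bar P:=\bar P_-+T'
$$
is a projection of rank $\dim\bar\pi_-+\rank\mathcal V$, and $\|[\bar P,\bar\pi(s)]\|\leq C/R$.

On elements of bounded length, the compression $\bar P\bar\pi(\cdot)\bar P$ is multiplicative up to $\bar P\bar\pi(\gamma)(1-\bar P)\bar\pi(\gamma')\bar P=O(R^{-2})$. Let $\phi_R(s)$ be the unitary part of $\bar P\bar\pi(s)\bar P$ on the range of $\bar P$. We have
\begin{equation}\label{size}
\df_\infty(\phi_R)\leq C/R^2,\qquad\dim\bar\pi_-\leq\dim\phi_R\leq e^{CR}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $\mathcal V$ to be the trivial line bundle. By line \eqref{size}, it suffices to bound $\dist_\infty(\phi_R)$ from below for large $R$. Suppose that a representation $\tau$ is within $\eta$ of $\phi_R$ on $S$. Let $\sigma$ be irreducible, and let $y$ be an intertwiner from $\sigma$ to $\tau$ with $\|y\|_2=1$. Then
$$
\|\bar\pi(s)y-y\sigma(s)\|_2\leq\eta+C/R.
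$$
Let $y'$ be the orthogonal projection of $y$ onto the intertwiners from $\sigma$ to $\bar\pi$. By property (T), $\|y-y'\|_2\leq1/10$ once $\eta$ and $1/R$ are smaller than a constant depending only on $\Gamma$ and $S$.

An intertwiner has the same mass over each point of $\overline\Gamma$, so $\|T'y'\|_2\leq\|Qy'\|_2\leq1/10$. As $\bar Py=y$, the intertwiner $\bar P_-y'=\bar Py'-T'y'$ is within $1/5$ of $y$. Thus the linear map $y\mapsto\bar P_-y'$ is injective, and the multiplicity of $\sigma$ in $\tau$ is at most its multiplicity in $\bar\pi_-$. This holds for all $\sigma$, which contradicts $\dim\tau=\dim\bar\pi_-+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{as}]
If $c$ is small, Theorem \ref{main} shows that a quasi-representation of defect at most $\epsilon$ and dimension at most $e^{c/\sqrt\epsilon}$ is close enough to a representation to have the same class in $K^0(M)$. (We may add a trivial summand if the dimension is one.) This gives the lower bound.

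Every class is a vector bundle minus a trivial bundle. So by line \eqref{size}, the upper bound follows once we show that $\alpha(\phi_R)-\alpha(\bar\pi_-)=[\mathcal V]$ for large $R$. Let $e$ be the Mishchenko projection, a matrix over $\C[\Gamma]\otimes C(M)$. The class $\alpha(\phi)$ is obtained by applying $\phi$ to $e$ and taking a nearby projection \cite[Sections 2 and 10]{Wil}. Hence
$$
\alpha(\phi_R)-\alpha(\bar\pi_-)=[\chi(A)]-[A_-],\quad\text{where }A=\bar P\bar\pi(e)\bar P\text{ and }A_-=\bar P_-\bar\pi(e).
$$
Conjugation by the self-adjoint unitary
$$
u=\begin{pmatrix}A_-&1-A_-\\1-A_-&A_-\end{pmatrix}
$$
takes $A_-\oplus(1-A_-)$ to $1\oplus0$, and takes $A\oplus(1-A_-)$ to $(1\oplus0)+u((A-A_-)\oplus0)u$. The last term is supported over a neighbourhood of $B$ of bounded width. It is therefore the same finite matrix whether it is computed over $\overline\Gamma$ or over $\Gamma$. So our class equals the relative index $[\chi(P\pi(e)P)]-[P_-\pi(e)]$.

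The commutator $[D,\pi(e)]$ is bounded. Compressing $D$ by $\pi(e)$ before applying the functional calculus therefore changes $P\pi(e)P$ by $O(1/R)$. So for large $R$ our class is the index of the family $\pi(e)D\pi(e)$ on the flat Hilbert bundle $Y\times_\Gamma\HH$. Over $y\in Y$, this operator is a convex combination of operators $D_{\gamma o}$ with $\gamma o$ at bounded distance from $y$. By (b) it is a bounded perturbation of the family $(D_y)$, and by (c) its index is $[\mathcal V]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{karea}]
We use the correspondence between almost flat bundles and quasi-representations \cite{CD,Hun}. The holonomy of a bundle with small curvature $\kappa$ is a quasi-representation of the same rank and of defect $O(\kappa)$, whose image under $\alpha$ is the class of the bundle. Conversely, $\alpha(\phi)$ is represented by a bundle of rank $\dim\phi$ and curvature $O(\df_\infty(\phi))$.

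Flat bundles have zero Chern numbers. So by Theorem \ref{main}, a bundle of rank at most $d$ with a non-zero Chern number has curvature at least $c/(\log d)^2$. For the opposite bound, apply Theorem \ref{as} to a class whose Chern character is non-zero in top degree.
\end{proof}

\end{document}
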